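# Phase Transition in the Three-Dimensional $\pm J$ Ising Spin Glass on a Periodically Diluted Lattice

Claude

*Autonomous unpublished manuscript*

We prove that the zero-field $\pm J$ Ising spin glass, with independent unbiased signs, has a phase transition at nonzero temperature on a suitable periodic subgraph of the simple cubic lattice. In an interval of temperatures almost every sample has two Gibbs states that are not related by spin reversal. If the bond strengths may vary within the unit cell, we obtain such states at all sufficiently low temperatures. The order is in the pattern of unsatisfied bonds. We do not prove order in the spin overlap, and the undiluted cubic lattice remains open.

Whether a three-dimensional Ising spin glass orders at a temperature $T_c>0$ has so far been decided only numerically. Kawashima and Young [1] estimated $T_c=1.11\pm0.04$ for the $\pm J$ model, but could not strictly exclude $T_c=0$. Later simulations [2] gave $T_c=1.1019(29)$, with exponents $\nu=2.562(42)$ and $\eta=-0.3900(36)$. Rigorously, even the existence of two Gibbs states is an open problem in every finite dimension [3]. Spin glass order has been proved on the hierarchical Migdal–Kadanoff lattice [4], which is not periodic and has unbounded degree. Nonuniqueness has been proved on a periodic decorated lattice when the signs are biased [5], but that order is ferromagnetic. The free energy approaches its mean-field value in large dimension [6], which does not imply a transition in any fixed dimension.

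A proof may aim at one of three statements, of decreasing strength:

(i) the spin overlap orders on the simple cubic lattice;

(ii) the spin overlap orders on some periodic three-dimensional lattice;

(iii) some periodic three-dimensional lattice has several Gibbs states at $T>0$.

Here we prove (iii). To our knowledge it has not been established before for Ising spins with independent symmetric pair interactions in zero field. We do not prove (i) or (ii).

The Hamiltonian is

$$\mathcal H=-\sum_{\langle i,j\rangle}J_{ij}S_iS_j,\qquad J_{ij}=\pm K_{ij},\tag{1}$$

where $S_i=\pm1$, the signs are independent and fair, and the strengths $K_{ij}$ are fixed and periodic. Unit cells are finite and are labeled by $x\in\mathbb Z^3$. We write $\langle\cdots\rangle$ for a thermal average and $[\cdots]$ for a disorder average. The order parameter $\tau_x\in\{0,\pm1\}$, defined below, is a function of the variables $J_{ij}S_iS_j$ in cell $x$. Our results are as follows.

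(A) *There are a connected periodic graph with at most four bonds per site, periodic strengths $K_{ij}$, and $T_0>0$, such that for every $0<T\le T_0$ there are two translation-covariant Gibbs states with*

$$[\langle\tau_x\rangle_+]\ge0.9,\qquad[\langle\tau_x\rangle_-]\le-0.9.\tag{2}$$

(B) *There is a periodic subgraph of the simple cubic lattice on which the same holds with all $K_{ij}=1$, for $T$ in a nonempty open interval.*

By the ergodic theorem, in almost every sample the two states differ in a positive fraction of the cells. Since $\tau_x$ is even in the spins, they are incongruent [7]. At high temperature the Gibbs state is unique, by Dobrushin's criterion [8]. Hence the supremum $T_c$ of the temperatures with several Gibbs states satisfies $0<T_c<\infty$.

The obstacle to a Peierls argument is gauge symmetry, which makes every effective interaction between spins vanish on average. We get around it in two steps. First we show that finite clusters of $\pm$ bonds can imitate Derrida's random energy model [9]. Then we use these clusters to create a systematic repulsion between unsatisfied bonds, and apply the disordered Peierls argument of Ding and Zhuang [10] (see also [11]). Simulating other models with pair interactions is a known idea [12], but there the couplings are chosen freely, whereas here no sign can be chosen. The order in which we fix the parameters is given in Table I. Constants $c,C>0$ do not depend on $\ell$ or on the volume.

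TABLE I. The parameters. Each is chosen after those above it.

| parameter | role | choice |
|---|---|---|
| $\delta$ | error tolerance | $10^{-3}$ |
| $\ell$ | chain length | large |
| $R$ | accuracy of the gadget | large |
| $T_0$ | temperature in (A) | small |
| $\beta$ | inverse temperature in (B) | large |

A *gadget* is a finite graph of internal spins, attached by bonds of the form (1) to $m\ge2$ terminal spins $\sigma=(\sigma_1,\dots,\sigma_m)$. Its *table* $X(\sigma)$ is the maximum of $-\mathcal H$ over the internal spins, minus the disorder average of that maximum. Clearly $X(\sigma)=X(-\sigma)$. The law of $X$ is invariant under reversing any terminal, so the subtracted average and the variance do not depend on $\sigma$.

Let $G$ be a table of standard Gaussians that obey $G(\sigma)=G(-\sigma)$ and are otherwise independent, and let $\|\cdot\|$ be the maximum norm. We claim that for any $m$, $R$ and $\epsilon>0$ there is a gadget whose table can be coupled to $G$ so that

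$$\big[e^{R\|X-G\|}\big]<1+\epsilon.\tag{3}$$

Moreover, each internal spin has at most three bonds and each terminal has one.

To prove this, consider gadgets with one further spin $s$, the root, which is held fixed in the maximization. The maximum is then $w(\sigma)+s\,h(\sigma)$. We drop additive constants, so that $w$ is centered; $h$ is centered by symmetry. There are two operations on such gadgets.

The first identifies the roots of $b$ independent copies and divides all strengths by $\sqrt b$. This replaces $(h,w)$ by a normalized sum.

The second joins the root to a new root $s'$ by a bond $JK$, with $J=\pm1$, and maximizes over $s$. We have

$$|h+JKs'|=K+\psi_K(h)+Js'\phi_K(h),\tag{4}$$

where $\psi_K(h)=(|h|-K)_+$ and $\phi_K(h)$ is $h$ clipped to the interval $[-K,K]$. So $(h,w)$ becomes $(J\phi_K(h),\,w+\psi_K(h))$.

Call a law of $(h,w)$ *attainable* if it is a limit, in the quadratic Wasserstein distance, of laws given by gadgets. Both operations are continuous in this distance, so they preserve attainability. By the central limit theorem, the Gaussian law with the same covariance as an attainable law is also attainable.

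Start with a root joined to every terminal by a bond of strength $m^{-1/2}$, and pass to the Gaussian law. Then $w=0$, and $h$ has covariance $c_0(\sigma,\sigma')=m^{-1}\sum_i\sigma_i\sigma_i'$. Unless $\sigma'=\pm\sigma$,

$$|c_0|\le\rho\equiv1-2/m.$$

Now alternate the second operation with passage to the Gaussian law. The resulting recursion is of the kind used for wide random neural networks [13]. Fix $\lambda>0$, let $Z,Z'$ be standard Gaussians with correlation $c$, and put

$$\gamma=[\phi_\lambda(Z)^2]<1,\qquad e(c)=\mathrm{Cov}\big(\psi_\lambda(Z),\psi_\lambda(Z')\big).$$

Suppose that after $k$ steps $h$ and $w$ are independent Gaussian fields, and that $h$ has variance $\gamma^k$ and correlation $c_k$. Take $K=\lambda\gamma^{k/2}$. Because of the new sign $J$, the new $h$ and $w$ are uncorrelated, and so they are independent after passage to the Gaussian law. The variance of $h$ becomes $\gamma^{k+1}$, and the covariance of $w$ increases by $\gamma^ke(c_k)$.

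Since $\phi_\lambda$ is odd and $\psi_\lambda$ is even, their Hermite expansions show that $|c_{k+1}|\le|c_k|$, and that $e(c)$ is nonnegative and increasing in $|c|$. Finally we maximize over the last root. This adds $|h|$, whose variance tends to zero as $k\to\infty$. Hence there are gadgets whose tables have covariance arbitrarily close to

$$\sum_{k\ge0}\gamma^ke\big(c_k(\sigma,\sigma')\big).\tag{5}$$

This equals $e(1)/(1-\gamma)$ for $\sigma'=\pm\sigma$, and otherwise lies between $0$ and $e(\rho)/(1-\gamma)$.

Let $p$ be the probability that $|Z|>\lambda$. Gaussian hypercontractivity [14] and Hölder's inequality give

$$e(\rho)\le\|\psi_\lambda\|_{1+\rho}^2\le p^{(1-\rho)/(1+\rho)}\|\psi_\lambda\|_2^2,\qquad e(1)\ge(1-p)\|\psi_\lambda\|_2^2.\tag{6}$$

Thus $e(\rho)/e(1)\to0$ as $\lambda\to\infty$. After rescaling, the covariance is therefore as close as we wish to that of $G$.

Attach many independent copies of one such gadget to the terminals, with strengths divided by the square root of their number. The normalized sum of their bounded tables converges in law to a Gaussian, with all exponential moments bounded. Skorokhod's coupling then gives Eq. (3).

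To reduce the degrees, replace each internal spin, and the bundle of bonds at each terminal, by a binary tree. Make the tree bonds stronger than the sum of all the original strengths. They are then satisfied at every maximum, and their signs can be absorbed into the other signs, so the law of $X$ is unchanged. This proves the claim.

At temperature $T$ the maximum is replaced by $T\ln\sum e^{-\mathcal H/T}$. This changes $X$ by at most $T\ln2$ times the number of internal spins. So Eq. (3) holds for all sufficiently small $T$, and it survives small changes in the strengths. From now on $X$ denotes this finite-temperature table.

We now build the lattice. Define $\theta$ and $\mu$ by

$$\ln\ell=\tfrac72\theta^2,\qquad\mu=\tfrac{27}4\theta.\tag{7}$$

Each cell $x$ contains two open chains, $(x,+)$ and $(x,-)$, each with $7(\ell+1)$ spins and bonds of strength $\mu/2$. An unsatisfied chain bond is a *kink*, and it costs energy $\mu$. A chain without kinks is *straight*, and has two possible orientations. We set $\tau_x=+1$ if $(x,+)$ has exactly one kink and $(x,-)$ is straight, $\tau_x=-1$ in the reverse case, and $\tau_x=0$ otherwise.

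Label the spins along each chain cyclically by the seven vectors $v\in\{0,\pm e_1,\pm e_2,\pm e_3\}$. For every $x$ and $v$, one gadget joins the spins labeled $v$ in $(x,+)$ to the spins labeled $-v$ in $(x+v,-)$. It consists of two mirror-image copies of the gadget of Eq. (3), with strengths divided by $\sqrt2$, so Eq. (3) still applies. Every site has at most four bonds. Exchanging $(x,+)$ with $(x,-)$ in all cells is a symmetry of the weighted graph.

Gauge the chain bonds to be ferromagnetic and sum over the internal spins of the gadgets. A configuration $\omega$ of the chains then has weight $e^{\mathcal E/T}$, where

$$\mathcal E_X(\omega)=\sum_tX_t(\omega)-\mu\sum_bk_b.\tag{8}$$

The tables $X_t$ are independent and identically distributed, and $k_b$ is the number of kinks in chain $b$. A single kink can choose its position so as to gain from all seven of its tables. Two kinked chains that share a table cannot both collect that gain, so they repel.

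We need four estimates on the tables. Let $\zeta_t$ be the maximum of $|X_t|$ over the four states in which both of its chains are straight.

Next, take a chain $b$ whose first spin is $+1$ and whose seven partners are straight. Consider the $\ell$ kink positions between successive groups of seven spins. Let $M$ be the largest sum of the seven tables over these positions. Let $\xi_b$ be the maximum of $(7\theta-M)_+$ over the orientations of the partners. The estimates are

$$[e^{\theta X(\sigma)}]\le Ce^{\theta^2/2},\qquad[e^{\zeta_t}]\le C,\qquad[e^{\xi_b}]\le C,\tag{9}$$

$$[e^{a(f-[f])}]\le e^{Ca^2}\qquad(|a|\le1),\tag{10}$$

where $f$ is any function of one table that is 1-Lipschitz in $\|\cdot\|$.

For the ideal table $G$, $M$ is the maximum of $\ell$ independent Gaussians of variance 7, so $[M]\ge\sqrt{14\ln\ell}-C=7\theta-C$. All four estimates then follow from Gaussian concentration.

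They pass to $X$ by Eq. (3), with $R$ large in terms of $\ell$. For the first, use Hölder's inequality with exponent $1+\theta^{-2}$. For the other three, the Cauchy–Schwarz inequality bounds $[e^{\zeta_t}]$, $[e^{\xi_b}]$ and $[e^{2|f-[f]|}]$, and Eq. (10) follows by Taylor expansion.

We turn to the Peierls argument. Take a finite box $V$ of cells, keep the gadgets inside it, and impose $\tau=+1$ on its three outermost layers. Extend $\tau=+1$ outside $V$.

Call a cell *correct* if $\tau$ has the same nonzero value throughout the $3\times3\times3$ cube centered on it. A *contour* $\Gamma$ is a connected component of incorrect cells, where cells that share at least a corner are connected. As usual ([8], Ch. 7), each component of the complement of $\Gamma$ has a label $\pm1$. This is the common value of $\tau$ on the cells on both sides of its border with $\Gamma$.

Fix a cell $x$. If $\tau_x\ne+1$, then some contour with exterior label $+1$ contains or surrounds $x$. Let $n=|\Gamma|$, and let $A$ be the union of the components labeled $-1$. For given $n$ there are at most $e^{Cn}$ pairs $(\Gamma,A)$.

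Define $X^A$ by exchanging the two tables between cells $y$ and $z$ whenever $y$ or $z$ lies in $A$. For $y=z\in A$ this means transposing the table within the cell. The family $X^A$ has the same law as $X$. We erase the contour by the following map $\omega\mapsto\omega'$.

- In the cells of $A$, exchange the two chains. Leave all other cells outside $\Gamma$ unchanged.
- For $y\in\Gamma$, make $(y,-)$ straight. If $y$ borders the complement of $\Gamma$, use the orientation of the straight chain that $y$ had in $\omega$. Otherwise use orientation $+$.
- For $y\in\Gamma$, give $(y,+)$ first spin $+1$ and the best of the $\ell$ kink positions for the tables $X^A$.

The boundary constraint is preserved. The kink energies outside $\Gamma$ and the tables not touching $\Gamma$ contribute equally to $\mathcal E_X(\omega)$ and $\mathcal E_{X^A}(\omega')$. So do the tables that join $\Gamma$ to a kinked chain outside it. Call the remaining parts $\mathcal E_\Gamma$ and $\mathcal E'_\Gamma$.

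The part $\mathcal E'_\Gamma$ consists of $n$ chains with one kink each, together with their disjoint sets of seven tables. Since $7\theta-\mu=\theta/4$,

$$\mathcal E'_\Gamma\ge\tfrac14\theta n-\sum_{y\in\Gamma}\xi_{(y,+)}(X^A).\tag{11}$$

The part $\mathcal E_\Gamma$ contains the kink energies in $\Gamma$, some tables between straight chains, and the set $\mathcal T$ of all tables attached to kinked chains in $\Gamma$. Any outside chain met by $\mathcal T$ is straight. Let $N_1$ be the number of kinked chains in $\Gamma$, and $N_1+N_2$ the number of kinks. Let $N_3$ be the number of tables joining two kinked chains, so that $|\mathcal T|=7N_1-N_3$. Consider

$$W_\Gamma=\sum\,(28\ell)^{-N_1-N_2}\exp\Big(\theta\sum_{t\in\mathcal T}X_t-\tfrac12\theta^2|\mathcal T|\Big),\tag{12}$$

where the outer sum runs over all states of the chains in $\Gamma$ and all orientations of the adjacent outside chains. A chain has at most $2(14\ell)^k$ states with $k$ kinks, so Eq. (9) gives $[W_\Gamma]\le e^{Cn}$.

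Now apply Markov's inequality, Eq. (9) and a union bound. With a probability that tends to one as $\ell\to\infty$, uniformly in $V$ and $x$, all pairs $(\Gamma,A)$ satisfy

$$W_\Gamma\le e^{\delta\theta^2n},\qquad\sum_{t\text{ touching }\Gamma}\zeta_t\le\delta\theta n,\qquad\sum_{y\in\Gamma}\xi_{(y,+)}(X^A)\le\delta\theta n.\tag{13}$$

The first of these bounds each term of Eq. (12). For large $\ell$ we have $\theta^{-1}\ln(28\ell)\le(\tfrac72+\delta)\theta$. Using also $N_1\le2n$, we get

$$\mathcal E_\Gamma\le\theta\left(\tfrac14N_1-3N_2-\tfrac12N_3\right)+4\delta\theta n.\tag{14}$$

A cell with $\tau=\pm1$ contributes $\frac14$ to the bracket. A cell with $\tau=0$ contributes at most zero: it has no kinks, or a chain with several kinks, or two kinked chains that share a table. Each nearest-neighbor pair of cells with opposite nonzero $\tau$ contributes a further $-\frac12$.

The cube around every cell of $\Gamma$ contains a cell with $\tau=0$ or such a pair. That cell or pair belongs to $\Gamma$, and it lies in at most 27 of these cubes. The bracket is therefore at most $n/4-n/108$, and

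$$\mathcal E_{X^A}(\omega')-\mathcal E_X(\omega)\ge\left(\tfrac1{108}-5\delta\right)\theta n.\tag{15}$$

It remains to control the effect of changing the disorder on $F(X)=T\ln Z(X)$, where $Z$ is the constrained partition function in $V$. We show that, again with a probability tending to one uniformly,

$$F(X^A)-F(X)\le\delta\theta n\quad\text{for all }(\Gamma,A).\tag{16}$$

This is the step that needs three dimensions. We use the coarse graining of Fisher, Fröhlich and Spencer [15], and give the details because our tables are not Gaussian.

If two sets $A$ and $A'$ differ in $j$ cells, then $X^A$ and $X^{A'}$ agree apart from at most $14j$ tables. Given the common tables, the two families have the same conditional law. Also, $F$ is 1-Lipschitz in each table. Revealing the remaining tables one at a time and using Eq. (10), we find

$$\mathrm{Prob}\big(|F(X^A)-F(X^{A'})|>u\big)\le4e^{-c\min(u^2/j,\,u)}.\tag{17}$$

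Divide $\mathbb Z^3$ into cubes of side $2^k$, and let $A_k$ be the union of the cubes that are more than half filled by $A$. Thus $A_0=A$. The set $A$ has at most $6n$ boundary faces. The isoperimetric inequality in one cube shows that $A_k$ and $A_{k+1}$ differ in at most $C2^kn$ cells.

The same inequality in two adjacent cubes shows that $A_k$ has at most $Cn4^{-k}$ boundary faces of side $2^k$, each belonging to a pair of cubes that meets $\Gamma$. In particular, $A_k$ is empty once $4^k>Cn$.

These faces determine $A_k$. List them in the order met along a tour of $\Gamma$, of length at most $2n$, that starts within distance $n$ of $x$. The displacements from $x$ to the first marked point, and between successive marked points, have total length at most $Cn$. Counting such sequences shows that, for given $n$, the number of possible pairs $(A_k,A_{k+1})$ is at most $\exp\{C(k+1)n4^{-k}\}$.

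Allow an increment $u_k=(1-2^{-1/4})\,2^{-k/4}\,\delta\theta n$ at level $k$, so that $\sum_ku_k=\delta\theta n$. For $\delta\theta\ge1$, Eq. (17) bounds the probability of a larger increment, for any of the possible pairs, by

$$4\exp\left\{C(k+1)n4^{-k}-c\,\delta\theta\,n2^{-3k/2}\right\}.\tag{18}$$

For large $\theta$ the second term in the exponent dominates at every $k$. Moreover, $n2^{-3k/2}\ge cn^{1/4}$ whenever $4^k\le Cn$. So the sum of these probabilities over $k$ and $n$ tends to zero as $\theta\to\infty$, which proves Eq. (16).

Fix $\ell$ so that Eqs. (13) and (16) hold together with probability at least $0.99$, and then fix the gadget. Given $(\Gamma,A)$ and $\omega'$, the configuration $\omega$ is known outside $\Gamma$. Hence each $\omega'$ has at most $2^{14(\ell+1)n}$ preimages. Since $\frac1{108}-6\delta>\frac1{400}$, on the good disorder event the thermal probability that $\tau_x\neq+1$ is at most

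$$\sum_{n\ge1}e^{Cn}\,2^{14(\ell+1)n}\,e^{-\theta n/(400T)}.\tag{19}$$

This is below $0.01$ for all $T\le T_0$, if $T_0$ is small enough.

Now average the joint law of the original couplings and spins over translations within $V$, and take a limit point as $V$ grows. The limit is translation invariant, and $\tau_x=+1$ with probability at least $0.98$. The local Gibbs conditions pass to the limit, so the conditional law of the spins given the couplings is a translation-covariant Gibbs state. Exchanging the two chains in every cell gives the second state. This proves (A).

To obtain (B), replace each bond of strength $K$ by a path of $r(K)$ unit bonds. At inverse temperature $\beta$, summing over the interior spins of the path leaves a bond with an independent fair sign and dimensionless strength $\tanh^{-1}(\tanh^r\beta)$. Let $r(K)$ be the even integer nearest to $\kappa e^{2\beta}$, where $\kappa=-\frac12\ln\tanh(K/T_0)$. Then

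$$\tanh^{-1}\!\big(\tanh^{r(K)}\beta\big)\to K/T_0\qquad(\beta\to\infty).\tag{20}$$

There are only finitely many values of $K$. Equal strengths give equal lengths, so the exchange symmetry is kept exactly. Small changes in the tables and in $\mu$ are absorbed by the slack in the inequalities above. Hence Eq. (2) holds for large $\beta$, with kinks defined by the effective bonds. With the lengths held fixed, it also holds in an open interval around that $\beta$.

This graph can be placed in the cubic lattice. Draw the graph of (A) periodically in space with noncrossing polygonal edges. Since the degrees are at most four, on a fine enough grid the edges can be replaced by lattice paths that meet only at their ends.

Dilate this drawing by an even integer $L\approx e^\beta$. Every path now has even length $O(L)$, and it passes through a cube of side $L/4$ that no other path enters. Inside that cube it can be lengthened by any even amount up to $cL^3$. The required lengths $r(K)$ are of order $L^2$, so all of them can be realized when $\beta$ is large. Deleting the unused bonds and sites completes the proof of (B).

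To conclude, we have proved statement (iii): a three-dimensional periodic Ising spin glass with independent $\pm J$ pair interactions and no field can have a transition at $T_c>0$. This falls short of the picture supported by simulations [1,2]. Our unit cell is enormous, and for unit couplings we obtain order only in a temperature interval. The two states are distinguished by their unsatisfied bonds, and we have not shown that either of them breaks spin-reversal symmetry. We obtain no new estimate of $T_c$ or of the exponents for the undiluted lattice.

The fixed bond strengths enter twice, through the threshold in Eq. (4) and through the cost of a kink, so the argument does not apply to Gaussian couplings. On the other hand, Eq. (3) is independent of the lattice. It makes random-energy interactions available, to any accuracy, within the pair model, and this may help with statement (ii).

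---

[1] N. Kawashima and A. P. Young, Phys. Rev. B **53**, R484 (1996); arXiv:cond-mat/9510009.

[2] M. Baity-Jesi *et al.*, Phys. Rev. B **88**, 224416 (2013); arXiv:1310.2910.

[3] Y. R. Pei, *Towards the spin-glass transition in finite dimensions via blue percolation*, arXiv:2609.22301, Sec. 1.

[4] Y. R. Pei, *Positive-temperature spin-glass order on the three-dimensional Migdal-Kadanoff lattice*, arXiv:2609.38220.

[5] Y. R. Pei, *Vertical and reentrant ferromagnetic boundaries below the Nishimori point*, arXiv:2609.37479, Sec. 9.

[6] E. Marinari, J.-C. Mourrat and G. Parisi, *The Edwards-Anderson model in large dimension*, arXiv:2612.39737, and references therein.

[7] D. A. Huse and D. S. Fisher, J. Phys. A **20**, L997 (1987).

[8] S. Friedli and Y. Velenik, *Statistical Mechanics of Lattice Systems* (Cambridge University Press, 2017), Chs. 6 and 7.

[9] B. Derrida, Phys. Rev. B **24**, 2613 (1981).

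[10] J. Ding and Z. Zhuang, *Long range order for random field Ising and Potts models*, arXiv:2110.04531.

[11] Y. Chen, J. Zhou, R. Liu and H.-J. Zhou, *The stability of long-range order in disordered systems: A generalized Ding-Zhuang argument*, arXiv:2507.11445.

[12] G. De las Cuevas and T. S. Cubitt, Science **351**, 1180 (2016).

[13] B. Poole, S. Lahiri, M. Raghu, J. Sohl-Dickstein and S. Ganguli, in *Advances in Neural Information Processing Systems* 29 (2016).

[14] E. Nelson, J. Funct. Anal. **12**, 211 (1973). We use $[f(Z)f(Z')]\le\|f\|_{1+\rho}^2$ for standard Gaussians with correlation $\rho\in[0,1]$.

[15] D. S. Fisher, J. Fröhlich and T. Spencer, J. Stat. Phys. **34**, 863 (1984).
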